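\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}
\let\H\relax
\DeclareMathOperator{\H}{H}

\newcommand{\CC}{\mathbb C}
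\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\RC}{\mathcal{RC}^+}
\newcommand{\ucA}{\mathscr A}
\newcommand{\Kbar}{\overline K}
\newcommand{\Qbar}{\overline{\QQ}}

\title{Zero-cycles and weak approximation on the moduli of abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cA_4$ be the coarse moduli space of principally polarised abelian
fourfolds. We show that $\cA_4\times\PP^4$ is birational over $\QQ$ to a
fibration over the moduli space of cubic surfaces, whose general fibre is
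a quotient of the Lagrangian Grassmannian $\LG(4,8)$ by $(\ZZ/2\ZZ)^6$.
We use this to prove that $\cA_4$ has an integral decomposition of the
diagonal, and that it satisfies weak approximation over every number
field. The latter answers the four-dimensional case of a question of
Loughran and Sankaran. Moreover one can prescribe the obstruction to
defining the approximating abelian variety over its field of moduli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Unirationality guarantees that a variety has many rational points, but it
says little about how they are distributed, or about how close the variety
is to being rational. We treat both matters for the coarse moduli space
$\cA_4$ of principally polarised abelian varieties (ppavs) of dimension
four, by giving an explicit description of its stable birational type.

\subsection{Rational points}
Loughran and Sankaran proved that $\cA_4$ and $\cA_5$ are unirational over
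$\QQ$, and asked whether these spaces satisfy weak approximation away from
a finite set of places \cite[Question~1.7]{LS}. For $\cA_4$ the answer is
yes, and no place has to be left out.

\begin{theorem}\label{thm:WA}
The coarse moduli space $\cA_4$ satisfies weak approximation over every
number field.
\end{theorem}

A rational point of $\cA_4$ need not come from an abelian variety over the
ground field. Let $U\subset\cA_4$ be the open set of ppavs whose only
automorphisms are $\pm1$. Over $U$ the moduli stack $\ucA_4$ is a
$\mu_2$-gerbe, and so defines a class $\alpha\in\Br(U)[2]$, which is
non-zero by a theorem of Shimura~\cite{Shi}. A point $a\in U(k)$ comes from
a ppav over $k$ exactly when $\alpha(a)=0$. This obstruction can be chosen
at will.

\begin{theorem}\label{thm:obstruction}
Let $k$ be a number field and $\beta\in\Br(k)[2]$. Let $\Sigma$ be a finite
set of places containing those where $\beta_v\ne0$, and for $v\in\Sigma$
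let $a_v\in U(k_v)$ satisfy $\alpha(a_v)=\beta_v$. Then there is a point
$a\in U(k)$, arbitrarily close to all the $a_v$, with $\alpha(a)=\beta$.
\end{theorem}

The case $\beta=0$ carries \cite[Thms~1.1, 1.6]{LS} over from dimension
three to dimension four.

\begin{corollary}\label{cor:lifting}
The stack $\ucA_4$ satisfies weak approximation over every number field.
In particular, principally polarised abelian fourfolds $A_p$ over $\FF_p$,
given for finitely many primes $p$, are the reductions of a single ppav
over $\QQ$.
\end{corollary}

\subsection{Rationality properties}
Whether $\cA_4$ is stably rational is an open problem, even over $\CC$. The
usual way to show that a unirational variety is not stably rational is to
obstruct the decomposition of its diagonal, through unramified cohomology
or by degeneration. We show that $\cA_4$ carries no such obstruction.

\begin{theorem}\label{thm:CH0}
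Let $\widetilde\cA_4$ be a smooth projective variety birational to $\cA_4$
over $\QQ$. Then $\deg\colon\CH_0(\widetilde\cA_{4,k})\to\ZZ$ is an
isomorphism for every field $k$ of characteristic $0$.
\end{theorem}

Equivalently, $\widetilde\cA_4$ has an integral Chow-theoretic
decomposition of the diagonal. It follows that its unramified cohomology,
in every degree and over every such field, comes from the ground field
\cite[\S1]{ACTP}, and that the integral Hodge conjecture holds for its
classes of degree four~\cite{CTV}.

\subsection{A fibration over the moduli of cubic surfaces}
All of these results rest on the following one. Let $K$ be the function
field over $\QQ$ of the moduli space of cubic surfaces. We write $\LG(4,8)$
for the variety of Lagrangian subspaces of an $8$-dimensional symplectic
space.

\begin{theorem}\label{thm:structure}
There exist a $K$-form $L$ of $\LG(4,8)$ with $L(K)\ne\varnothing$, and a
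finite $K$-subgroup scheme $\Gamma\subset\Aut L$ with
$\Gamma(\Kbar)\cong(\ZZ/2\ZZ)^6$, such that
\[
\QQ(\cA_4\times\PP^4)\cong K(L/\Gamma).
\]
The absolute Galois groups of $K$ and of $K\Qbar$ both act on
$\Gamma(\Kbar)$ as the full Weyl group $W(E_6)$ acts on $E_6/2E_6$.
\end{theorem}

We start from Donagi's theorem that $\cA_4$ is birational to a cover of
degree $528$ of the moduli space of cubic threefolds. After choosing a line
on the cubic we parametrise this cover by $5\times5$ matrices. Fixing a
hyperplane section through the line cuts the matrices down to $\SO_5$,
whose double cover $\Symp_4$ is an open subset of $\LG(4,8)$. The main task
is to show that this compactification does not depend on the line. We do so
by finding the base points of a linear system, and the reason that there
are no unexpected ones is the identity
\[
\deg\LG(4,8)=768=\frac{64\cdot528}{48}+64.
\]

\subsection{Questions}
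We prove Theorem~\ref{thm:CH0} by finding stably rational covers of
$\cA_4\times\PP^4$ of degrees $27$ and $64$. We have not been able to find
one of degree~$1$.

\begin{question}
Is the coarse moduli space $\cA_4$ stably rational, or at least retract
rational?
\end{question}

\subsection*{Conventions}
Except in Corollary~\ref{cor:lifting}, all varieties are defined over
fields of characteristic $0$, and moduli spaces are coarse and defined over
$\QQ$. Weak approximation for a singular variety refers to its smooth
locus; it is a stable birational invariant. For stacks we use the
definition in \cite[\S4]{LS}. The transpose of a matrix $u$ is $u^\top$,
and $\Or_5$ is the orthogonal group of the sum of five squares.

\section{Background on moduli}\label{sec:background}

We collect here what we need about cubic threefolds and Prym varieties.
Unless we say otherwise the ground field in this section is $\CC$.

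\subsection{Earlier work}
The unirationality of $\cA_4$ over $\CC$ is due to Clemens~\cite{Cle}, with
later proofs by Verra~\cite{Ver} and by Izadi, Lo Giudice and
Sankaran~\cite{ILS}. The last of these was made to work over $\QQ$
in~\cite{LS}. The link with cubic threefolds was found by Donagi~\cite{Don}.

Izadi~\cite{Iza} realised the cubic threefold attached to $A\in\cA_4$ inside
the linear system $|2\Theta|_{00}\cong\PP^4$, and related its hyperplane
sections to the $27$ points in a fibre of the Prym map in genus six. That
linear system maps the Kummer variety of $A$ to $\PP^4$ with degree $64$,
and we expect that this is another description of our cover
$L\to L/\Gamma$. The group $\PSp_8=\Aut\LG(4,8)$ also appears in recent work
of Kr\"amer, Litt and Maculan~\cite{KLM}, as a monodromy group for double
covers of Fano surfaces. We do not use either of these results.

\subsection{Cubic threefolds}\label{subsec:cubics}
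A line $\ell$ on a cubic threefold $X$ is of the \emph{first type} if there
are coordinates $a,b,x,y,w$ in which $\ell=\{x=y=w=0\}$ and $X$ has equation
\begin{equation}\label{eqn:F}
F=xa^2+2yab+wb^2+2aB_1+2bB_2+B_3,
\end{equation}
where $B_1,B_2,B_3$ are forms in $x,y,w$ of degrees $2,2,3$. Put
$\Delta=y^2-xw$. Projection from $\ell$ is a conic bundle, whose
discriminant is the plane quintic $Q$ with equation
\begin{equation}\label{eqn:G}
G=\Delta B_3+wB_1^2-2yB_1B_2+xB_2^2.
\end{equation}
If $Q$ is smooth then so is $X$. If $X$ is smooth (resp.\ a general cubic
with one node) then a general line is of the first type and $Q$ is smooth
(resp.\ has one node and no other singularity): see \cite{Bea1} and
\cite[\S3]{CML}.

Suppose that $Q$ is smooth. On the conic $\Delta=0$, parametrised by
$(x,y,w)=(s^2,st,t^2)$, we have
\begin{equation}\label{eqn:square}
G=(sB_2-tB_1)^2.
\end{equation}
So the conic cuts out a divisor $2\mathfrak d$ on $Q$, and
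$\sigma=\cO_Q(\mathfrak d)(-1)$ is a point of order two of $JQ$. The
intermediate Jacobian $JX$ is the Prym variety of $(Q,\sigma)$, and
$JX[2]=\sigma^\perp/\langle\sigma\rangle$.

The theta characteristics $\cO_Q(1)$ and $\sigma(1)$ are odd. Hence, by the
Riemann--Mumford relation, a point $\nu\in JQ[2]$ lies in $\sigma^\perp$ if
and only if $\nu(1)$ and $\nu\otimes\sigma(1)$ have the same parity. This is
the parity of the corresponding point $\delta\in JX[2]$, and it does not
depend on $\ell$ \cite[\S5.1]{Don}. Thus an \emph{even} point $\delta$ is
the same as an unordered pair $\{\vartheta,\vartheta\otimes\sigma\}$ of even
theta characteristics on $Q$. There are $2080$ even theta characteristics
and $1024$ pairs of mixed parity, so $JX$ has $528$ even points. We denote
by $\RC$ the moduli space of pairs $(X,\delta)$ with $\delta$ even.

\subsection{Prym curves}\label{subsec:prym}
Let $(C,\eta)$ be a general point of the moduli space $\cR_5$ of curves of
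genus five with a point of order two in the Jacobian. The singular quadrics
containing the canonical model of $C$ form a plane quintic $Q$. Their
rulings define a point $\nu\in JQ[2]$, and $JC$ is the Prym variety of
$(Q,\nu)$. Of the two lifts of $\eta\in JC[2]=\nu^\perp/\langle\nu\rangle$
there is just one, $\sigma$, for which $\sigma(1)$ is odd. The pair
$(Q,\sigma)$ comes from a cubic threefold $X$ with a line, and $\nu$ defines
an even point $\delta$. Put $\kappa(C,\eta)=(X,\delta)$.

\begin{theorem}[Donagi {\cite[Thms~5.1--5.3]{Don}}]\label{thm:Donagi}
There is a birational map $\chi\colon\cA_4\dashrightarrow\RC$ such that
$\kappa=\chi\circ\cP$, where $\cP\colon\cR_5\to\cA_4$ is the Prym map.
\end{theorem}

Both $\kappa$ and the dominant map $\cP$ commute with the automorphisms of
the field $\CC$, so $\chi$ is defined over $\QQ$.

We use two auxiliary moduli spaces: the space $\cF$ of triples
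$(X,\delta,\ell)$ with $\ell\subset X$ a line, and the space $\cH$ of
triples $(X,\delta,\Pi)$ with $\Pi$ a hyperplane. Both are geometrically
irreducible. A general cubic threefold has no non-trivial automorphism, so
the generic one is defined over the function field of its moduli space. It
is a divisor of degree $3$ in a Severi--Brauer variety of dimension $4$,
which is trivial because $3$ is prime to $5$. Therefore
\begin{equation}\label{eqn:H}
\QQ(\cH)\cong\QQ(\cA_4\times\PP^4).
\end{equation}

\section{Rationality results}\label{sec:rationality}

\subsection{Cubic threefolds with a line}\label{subsec:lines}
Let $\Or_5=\SO_5\times\{\pm1\}$ act on the space $\Mat_5$ of $5\times5$
matrices, with $\SO_5$ acting by conjugation and $-1$ by transposition.

\begin{theorem}\label{thm:F}
The variety $\cF\times\PP^3$ is birational over $\QQ$ to $\Mat_5/\Or_5$.
Hence $\cF$ is stably rational over $\QQ$.
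\end{theorem}

We begin with a normal form. Let $\cN$ be the $15$-dimensional affine space
of forms~\eqref{eqn:F} with $B_3$ arbitrary and
\begin{equation}\label{eqn:normal}
B_1=-(e_3y^2+e_4yw+e_5w^2),\qquad B_2=x^2+e_1xy+e_2y^2.
\end{equation}
On the conic we then have $sB_2-tB_1=\sum_{i=0}^5e_is^{5-i}t^i$, where
$e_0=1$. Let $\cN^+$ be the variety of pairs $(F,\delta)$, with $F\in\cN$
smooth and $\delta$ even.

\begin{lemma}\label{lem:normal}
The variety $\cN^+$ is birational over $\QQ$ to $\cF\times\PP^3$.
\end{lemma}
\begin{proof}
Take a general pair $(X,\ell)$ with a general isomorphism
$\PP^1\cong\ell$, and write an equation~\eqref{eqn:F} in which $(a:b)$ is
the given coordinate on $\ell$. Adding linear forms $l_1,l_2$ in $x,y,w$ to
$a,b$ adds $(xl_1+yl_2,\,yl_1+wl_2)$ to $(B_1,B_2)$. These pairs fill the
$6$-dimensional kernel of the surjection $(B_1,B_2)\mapsto sB_2-tB_1$ onto
binary quintics. So there is a unique choice of $l_1,l_2$ that gives
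\eqref{eqn:normal} apart from the coefficient $e_0$ of $x^2$. The only
remaining freedom is to rescale $(a,b)$ and $F$, which multiplies
$(B_1,B_2,B_3)$ by $(c,c,c^2)$, and it is used up by setting $e_0=1$. Thus
$\cN^+$ is birational to the bundle over $\cF$ of isomorphisms
$\PP^1\cong\ell$. This bundle is generically trivial, as $\ell$ is a line in
$\PP^4$.
\end{proof}

For $u\in\Mat_5$ consider the symmetric matrix of linear forms
\[
M_u=xI+y(u+u^\top)+w\,u^\top u.
\]
On the conic it equals $(sI+tu)^\top(sI+tu)$. Define the $e_i$ by
$\det(sI+tu)=\sum e_is^{5-i}t^i$, and $B_1,B_2$ by~\eqref{eqn:normal}. Then
$\det M_u$ and $wB_1^2-2yB_1B_2+xB_2^2$ agree on the conic. So there is a
unique $B_3$ for which \eqref{eqn:G} holds with $G=\det M_u$. This defines a
form $F_u\in\cN$, with discriminant $Q_u=\{\det M_u=0\}$.

Call $u$ \emph{good} if its eigenvalues are distinct and $Q_u$ is smooth. In
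that case the cokernel $\vartheta_u$ of
$M_u\colon\cO_{\PP^2}(-2)^5\to\cO_{\PP^2}(-1)^5$ is a theta characteristic
on $Q_u$ with no sections, and it determines $M_u$ up to congruence
\cite[Prop.~4.2]{Bea2}, \cite[Ch.~VI]{Bea1}. Along $Q_u$ the matrix $M_u$
has corank one, and its kernels form the line bundle
$\vartheta_u^{-1}(-1)\subset\cO^5$.

\begin{lemma}\label{lem:matrices}
Over an algebraically closed field the following hold.
\begin{enumerate}
\item Good matrices exist.
\item We have $F_{u^\top}=F_u$, and if $u$ is good then
$\vartheta_{u^\top}\cong\vartheta_u\otimes\sigma$. Thus a good matrix
defines a point $(F_u,\delta_u)\in\cN^+$.
\item Two good matrices define the same point of $\cN^+$ if and only if they
lie in the same $\Or_5$-orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may work over $\CC$. Take $u=\diag(d_i)+\epsilon A$, with the $d_i$
distinct and $A$ skew-symmetric with all off-diagonal entries non-zero. For
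$\epsilon=0$ the curve $Q_u$ is the union of the five lines
$l_i=x+2d_iy+d_i^2w=0$. It has ten nodes, none of them on $w=0$. Modulo
$\epsilon^2$ the diagonal entries of $M_u$ are the $l_i$ and the others are
$\epsilon w(d_i-d_j)A_{ij}$. Near the node $l_i=l_j=0$, taking a Schur
complement gives $Q_u$ the equation
\[
\big(l_i+O(\epsilon^2)\big)\big(l_j+O(\epsilon^2)\big)
=\big(\epsilon w(d_i-d_j)A_{ij}+O(\epsilon^2)\big)^2.
\]
So every node is smoothed for small $\epsilon\ne0$.

(2) Put $T=yI+wu$. Then
\[
T^\top T=wM_u+\Delta I,\qquad TT^\top=wM_{u^\top}+\Delta I.
\]
Hence $\det M_u=\det M_{u^\top}$, which gives $F_u=F_{u^\top}$, and also
$M_{u^\top}T=TM_u$. So $T$ maps the kernel of $M_u$ to that of $M_{u^\top}$,
and defines a section of the line bundle
$\vartheta_u\otimes\vartheta_{u^\top}^{-1}(1)$, of degree $5$. The section is
non-zero because $\det T$ is a product of linear forms. At each of the five
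points of $\mathfrak d$ the kernel of $M_u$ is that of $sI+tu$, and
$T=t(sI+tu)$. So the divisor of the section is $\mathfrak d$, as required.

(3) The `if' part is clear from (2). Suppose that $u$ and $u'$ define the
same point. After transposing $u'$ if necessary we have
$\vartheta_u\cong\vartheta_{u'}$, so $M_{u'}=\gamma^\top M_u\gamma$ for some
$\gamma\in\GL_5$. The coefficient of $x$ shows that $\gamma$ is orthogonal.
After conjugating by $\pm\gamma\in\SO_5$ we may assume that $M_u=M_{u'}$.
Now $u$ and $u'$ have the same $e_i$, so the same five eigenvalues. For each
eigenvalue $d$, both eigenspaces equal the kernel of $M_u(d^2,-d,1)$. Thus
$u=u'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:F}]
The action of $\Or_5$ is generically free. Indeed, an orthogonal matrix that
commutes with $u$ also commutes with $u^\top$, and for general $u$ these two
generate $\Mat_5$. Moreover $u$ is not $\SO_5$-conjugate to $u^\top$, because
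$\vartheta_u\not\cong\vartheta_{u^\top}$.

By Lemma~\ref{lem:matrices} the map $\Mat_5/\Or_5\dashrightarrow\cN^+$, which
is defined over $\QQ$, is generically injective. Both sides are
geometrically irreducible of dimension $15$, so it is birational. Together
with Lemma~\ref{lem:normal} this proves the first part. By the no-name lemma
\cite[\S3]{CTS}, the quotients of any two generically free representations
of $\Or_5$ are stably birational. For $\Mat_5$ with the action by left
multiplication, the quotient is birational to the vector space of quadratic
forms in five variables. This proves the second part.
\end{proof}

\subsection{Cubic threefolds with a hyperplane section}\label{subsec:sections}
The proof of Theorem~\ref{thm:structure} occupies this subsection and the
next two. Let $S=\{f=0\}\subset\PP^3_K$ be the generic cubic surface; it has
no non-trivial automorphism. A cubic threefold with hyperplane section $S$
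has an equation
\[
f+\tau f_1+\tau^2f_2+\tau^3f_3=0,\qquad\deg f_i=3-i.
\]
There is a unique translation of the variables of $f$ by multiples of $\tau$
that brings $f_1$ into a fixed complement of the span of the partial
derivatives of $f$. After that we can only rescale $\tau$. So these
threefolds are parametrised by the weighted projective space
\[
\WW=\PP(1^6,2^4,3)
\]
over $K$, in which the coefficients of $f_i$ have weight $i$. Changing the
complement amounts to a graded change of coordinates. Let $Z$ be the generic
fibre of the map that sends $(X,\delta,\Pi)\in\cH$ to $X\cap\Pi$. Then
$K(Z)=\QQ(\cH)$, and $Z\dashrightarrow\WW$ has degree $528$.

Until \S\ref{subsec:descent} we work over $\Kbar$. Choose a line
$\ell\subset S$. The residual conics cut out a base point free pencil on
$\ell$, which we may take to be spanned by $a^2$ and $b^2$. Translating $a$
and $b$ as before, we may assume that $B_1$ is a multiple of $w^2$ and $B_2$
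a multiple of $x^2$. Neither is zero, since $S$ has no Eckardt point. So
after rescaling
\[
f=xa^2+wb^2-2e_5aw^2+2bx^2+c_0(x,w),\qquad e_5\ne0.
\]
The discriminant of the conic bundle on $S$ is
\[
x^5+e_5^2w^5-xwc_0=\prod_{i=1}^5(x+\lambda_iw),
\]
where the $\lambda_i$ are distinct and non-zero. Choose square roots $z_i$ of
the $\lambda_i$ with product $e_5$, and put $z=\diag(z_i)$ and
$\lambda=z^2$.

Let $\cN_S\subset\cN$ be the space of forms that restrict to $f$ at $y=0$.
If we write $B_3=\sum_jc_j(x,w)y^j$ and take $\tau=y$, such a form has
\begin{gather*}
f_1=2ab-2e_4aw+2e_1bx+c_1,\\
f_2=-2e_3a+2e_2b+c_2,\qquad f_3=c_3.
\end{gather*}
The monomials $ab,aw,bx,x^2,xw,w^2$ span a complement of the partial
derivatives of $f$. So $\cN_S$ is the affine chart $h=1$ of $\WW$, where $h$
is the coefficient of $2ab$ in $f_1$. The hyperplane $h=0$ consists of the
cubics on which $\ell$ is not of the first type.

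\begin{lemma}\label{lem:SO5}
The map $g\mapsto(F_{gz},\delta_{gz})$ identifies $Z_{\Kbar}$ birationally
with the quotient of $\SO_5$ by the group of order $32$ generated by
transposition and by conjugation by diagonal elements of $\SO_5$.
\end{lemma}
\begin{proof}
By \S\ref{subsec:lines}, for all $F$ in a dense open subset of $\cN$ defined
over $\QQ$, each of the $528$ points of $\cN^+$ above $F$ comes from a good
matrix. Replacing $u$ by a multiple $cu$ corresponds to a diagonal change of
coordinates, which replaces $z$ by $cz$, and we may take the open set to be
stable under these changes. As $S$ has four moduli, the ratios $z_i/z_1$,
$i>1$, are algebraically independent over $\QQ$. So the open set meets
$\cN_S$.

Now $F_u\in\cN_S$ if and only if $u^\top u$ has eigenvalues $\lambda_i$ and
$\det u=e_5$. We can then conjugate $u$ by $\SO_5$ so that $u^\top u=z^2$,
uniquely up to diagonal matrices. This says that $u=gz$ with $g\in\SO_5$.
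Finally $(gz)^\top$ is conjugate to $g^\top z$ by $g$, and the result follows
from Lemma~\ref{lem:matrices}.
\end{proof}

Let $V$ be a $4$-dimensional symplectic space and $V^-$ the same space with
the opposite form. Let $L\cong\LG(4,8)$ be the Lagrangian Grassmannian of
$V\oplus V^-$. Its Picard group is generated by the Pl\"ucker class $H$, and
\[
\dim L=10,\qquad K_L=-5H,\qquad H^{10}=768.
\]
Taking graphs embeds $\Symp(V)$ in $L$. The complement is the zero divisor
of a Pl\"ucker coordinate, which we also call $h$, and the other Pl\"ucker
coordinates are $h$ times the minors of $\tilde g\in\Symp(V)$. The action on
the primitive part of $\bigwedge^2V$ gives the double cover
$\Symp(V)\to\SO_5$, $\tilde g\mapsto g$.

Let $\widetilde\Gamma\subset\Symp(V\oplus V^-)$ be generated by the elements
$(\gamma,\gamma)$ with $\gamma\in\Symp(V)$ lying over a diagonal matrix, by
$\iota=(1,-1)$, and by $(v,v')\mapsto\sqrt{-1}\,(v',v)$. It is extraspecial
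of order $2^7$, being the central product of extraspecial groups of orders
$2^5$ and $2^3$. Put
\[
\Gamma=\widetilde\Gamma/\{\pm1\}\cong(\ZZ/2\ZZ)^6.
\]
The three kinds of generator act on $\Symp(V)\subset L$ by conjugation,
negation and inversion. So by Lemma~\ref{lem:SO5} the variety $Z_{\Kbar}$ is
birational to $L/\Gamma$, and we obtain a $\Gamma$-invariant rational map
\[
\Psi\colon L\dashrightarrow\WW,\qquad\deg\Psi=64\cdot528.
\]

\subsection{The base points}\label{subsec:base}
The key result is the following.

\begin{theorem}\label{thm:base}
There is a point $P\in L$, whose $\Gamma$-orbit has $64$ elements, with the
following property. Let $\widetilde L\to L$ be the blow-up of the orbit and
$E$ the total exceptional divisor. Then $\Psi$ extends to a morphism
$\widetilde L\to\WW$, and $\Psi^*\cO_\WW(6)=6(H-E)$.
\end{theorem}

The entries of $\hat g=hg$ are linear forms in the Pl\"ucker coordinates, and
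\begin{equation}\label{eqn:orth}
\hat g^\top\hat g=\hat g\hat g^\top=h^2I.
\end{equation}

\begin{lemma}\label{lem:finite}
The map $\pi=(h:\hat g)\colon L\to\PP^{25}$ is a finite morphism. If $g_0$ has
rank $2$ and $g_0^\top g_0=g_0g_0^\top=0$, then $\pi^{-1}(0:g_0)$ contains a
point not fixed by $\iota$.
\end{lemma}
\begin{proof}
The group $\Symp(V)^2$ has three orbits on $L$, distinguished by the
dimension of the intersection with $V\oplus0$. Use a symplectic basis
$v_1,v_2,v_1',v_2'$ of $V$. The only closed orbit contains the limit of
$\tilde g=\diag(\rho,\rho,\rho^{-1},\rho^{-1})$ as $\rho\to\infty$. All minors
of this matrix are $O(\rho^2)$, and $g$ has the eigenvalue $\rho^2$, so
$\hat g\ne0$ at the limit. The common zero locus of $h$ and $\hat g$ is closed
and invariant, so it is empty. As $H$ is ample, $\pi$ is finite.

The matrices $g_0$ form a single orbit under $\SO_5\times\SO_5$, because
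$\SO_5$ is transitive on isotropic planes and the stabiliser of such a plane
acts on it through the whole of $\GL_2$. So it suffices to treat one of them.
The limit of $\tilde g=\diag(\rho,1,\rho^{-1},1)$ lies over such a matrix,
since $g$ has eigenvalues $\rho,\rho,1,\rho^{-1},\rho^{-1}$. The limiting
subspace contains $(v_2,v_2)$ but not $(v_2,-v_2)$.
\end{proof}

Put $R=\hat gz+z\hat g^\top$.

\begin{lemma}\label{lem:degrees}
The map $\Psi$ is given by eleven forms, of which the first is $h$, such that
each coordinate of weight $j$ is a homogeneous polynomial of degree $j$ in $h$
and the entries of $R$. Where all eleven vanish,
$\det(xI+\tau R+w\lambda)$ is independent of $\tau$.
\end{lemma}
\begin{proof}
On the chart $h=1$ we have $G=\det(xI+yR+w\lambda)$, so the coefficient of
$y^j$ in $G$ has degree $j$ in $R$. Hence the coefficients of $s^{10-j}t^j$
and of $s^jt^{10-j}$ in $G(s^2,st,t^2)$ have degree at most $j$. By
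\eqref{eqn:square} these are $2e_1$ and $2e_4e_5$ for $j=1$, and
$2e_2+e_1^2$ and $2e_3e_5+e_4^2$ for $j=2$. As $e_5$ is a non-zero constant,
$e_1,e_4$ have degree at most $1$ and $e_2,e_3$ have degree at most $2$. So
the coefficients of $y^j$ in $B_1$ and $B_2$ have degree at most $j$. By
\eqref{eqn:G} the same is true of
$\Delta B_3=\sum_j(c_{j-2}-xwc_j)y^j$, and by induction $c_j$ has degree at
most $j$.

The first assertion follows on homogenising. For the second, put $y=h\tau$ in
\eqref{eqn:G}. This expresses $\det(xI+\tau R+w\lambda)$ as a polynomial in
which each term involving $\tau$ is divisible by one of the eleven forms.
\end{proof}

We call the common zero locus of these forms the \emph{base locus}. To find a
point of it, put $p(\mu)=\prod_i(\mu-\lambda_i)$ and choose a vector $\xi$
with $\xi_i^2=\lambda_i/p'(\lambda_i)$. For a function $r$ on
$\{1,\dots,5\}$ write $\langle r\rangle=\sum_i\xi_i^2r_i$. Partial fractions
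give
\[
\phi(\mu):=\langle(\lambda-\mu)^{-1}\rangle=-\mu/p(\mu),
\]
and expanding at $0$ and at $\infty$ we find
\begin{equation}\label{eqn:moments}
\langle\lambda^j\rangle=0\quad(-1\le j\le2),\qquad
\langle\lambda^{-2}\rangle\ne0,\qquad\langle\lambda^3\rangle=1.
\end{equation}
Let $u_0$ be the skew-symmetric matrix with entries
$(\lambda_i-\lambda_j)\xi_i\xi_j$. Its image is spanned by $\xi$ and
$\lambda\xi$. By \eqref{eqn:moments} we have $u_0^2=u_0\lambda^{-1}u_0=0$, so
$g_0=u_0z^{-1}$ is as in Lemma~\ref{lem:finite}. Let $P$ be a point of
$\pi^{-1}(0:g_0)$ that is not fixed by $\iota$. Both $h$ and $R$ vanish at
$P$.

\begin{lemma}\label{lem:isolated}
The point $P$ has trivial stabiliser in $\Gamma$, and is an isolated point of
the base locus.
\end{lemma}
\begin{proof}
The off-diagonal entries of $g_0$ are non-zero, so no non-trivial diagonal
element of $\SO_5$ conjugates $g_0$ to a multiple of itself. None conjugates
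$g_0^\top$ to a multiple of $g_0$ either, because the ratios
$(g_0)_{ji}^2/(g_0)_{ij}^2=\lambda_j/\lambda_i$, $i\ne j$, are not all equal.
So the stabiliser of $P$ is contained in $\langle\iota\rangle$, and hence is
trivial.

Suppose that the base locus contains a branch of a curve through $P$, with
parameter $\epsilon$. Along it $h=0$. By \eqref{eqn:orth} the matrix
$u=\hat gz$ then satisfies $u^\top u=u\lambda^{-1}u^\top=0$, and so has
constant rank $2$ near $P$.

Assume first that $R=u+u^\top$ vanishes along the branch. Then $u$ is
skew-symmetric, so it is determined up to a scalar by its image. This image is
one of the $16$ lines on the smooth surface
$\sum v_i^2=\sum v_i^2/\lambda_i=0$ in $\PP^4$. So $\pi$ contracts the branch,
contrary to Lemma~\ref{lem:finite}.

Thus $R=\epsilon^n\rho+O(\epsilon^{n+1})$ for some $n$ and some symmetric
matrix $\rho\ne0$. By Lemma~\ref{lem:degrees} the coefficients of $\tau$ and
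$\tau^2$ in $\det(xI+\tau R+\lambda)$ vanish. They are homogeneous in $R$, so
they vanish for $\rho$ as well. Putting $x=-\lambda_i$ in each of them gives
\begin{equation}\label{eqn:rho}
\rho_{ii}=0,\qquad\sum_{j\ne i}\frac{\rho_{ij}^2}{\lambda_i-\lambda_j}=0
\qquad(1\le i\le5).
\end{equation}
The quadratic form $R$ vanishes on $\ker u$. So $\rho$ vanishes on $\ker u_0$,
which is the orthogonal complement of $\xi$ and $\lambda\xi$. This means that
\[
\rho_{ij}=\xi_i\xi_j(r'_i+r'_j+\lambda_ir_j+\lambda_jr_i)
\]
for some $r$ and $r'$. From $\rho_{ii}=0$ we get $r'_i=-\lambda_ir_i$, and so
$\rho_{ij}=\xi_i\xi_j(\lambda_i-\lambda_j)(r_j-r_i)$. The rest of
\eqref{eqn:rho} becomes
\begin{equation}\label{eqn:r1}
\sum_j\xi_j^2(\lambda_i-\lambda_j)(r_i-r_j)^2=0\qquad(1\le i\le5).
\end{equation}
We show that $r$ is constant, which contradicts $\rho\ne0$. We are free to
rescale $r$ and to add a constant to it. Put
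$m(\mu)=\mu\langle r\rangle-\langle\lambda r\rangle$. By
\eqref{eqn:moments}, equation \eqref{eqn:r1} can be written as
\begin{equation}\label{eqn:r2}
2r_i\,m(\lambda_i)=\lambda_i\langle r^2\rangle-\langle\lambda r^2\rangle.
\end{equation}

Suppose that $m=0$. Then $r$ is orthogonal to $1$ and $\lambda$ for the
non-degenerate pairing $\langle rr'\rangle$, so by \eqref{eqn:moments} it is a
combination of $1,\lambda,\lambda^{-1}$. Take $r=c\lambda+c'\lambda^{-1}$. By
\eqref{eqn:r2} both $\langle r^2\rangle=c'^2\langle\lambda^{-2}\rangle$ and
$\langle\lambda r^2\rangle=c^2$ vanish, so $r=0$.

Suppose now that $m\ne0$. If $m$ is constant then \eqref{eqn:r2} makes $r$ a
combination of $1$ and $\lambda$, which forces $m=0$. So $m$ has a root $\mu$.
If $\mu$ is one of the $\lambda_i$, say $\lambda_1$, then \eqref{eqn:r2} gives
$r_2=\dots=r_5$, and \eqref{eqn:r1} for $i=2$ gives $r_1=r_2$. Otherwise
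\eqref{eqn:r2} allows us to take $r=(\lambda-\mu)^{-1}$. Then
\[
\langle r\rangle=\phi,\quad\langle\lambda r\rangle=\mu\phi,\quad
\langle r^2\rangle=\phi',\quad\langle\lambda r^2\rangle=\phi+\mu\phi',
\]
all evaluated at $\mu$, and \eqref{eqn:r2} reads $3\phi=(\lambda_i-\mu)\phi'$
for every $i$. Thus $\phi(\mu)=0$, so again $m=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
The line bundle $\cO_\WW(6)$ is globally generated and has degree
$6^{10}/48$. Take ten general sections of it, and let
$D_1,\dots,D_{10}\in|6H|$ be the divisors obtained by substituting the forms of
Lemma~\ref{lem:degrees}. Their intersection number is $768\cdot6^{10}$. Outside
the base locus they meet in
\[
64\cdot528\cdot6^{10}/48=704\cdot6^{10}
\]
points. As $h$ and $R$ vanish at $P$, each $D_i$ has multiplicity at least $6$
there. By $\Gamma$-invariance and Lemma~\ref{lem:isolated}, each of the $64$
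points in the orbit of $P$ is an isolated point of the intersection and
contributes at least $6^{10}$. This accounts for the whole intersection number.

Any further component of the intersection would make a positive contribution,
since $H$ is very ample \cite[\S\S12.2--12.3]{Ful}. So the base locus is the
orbit of $P$, and each of its points contributes exactly $6^{10}$. By
\cite[Cor.~12.4]{Ful}, at each such point the $D_i$ have multiplicity exactly
$6$ and their projectivised tangent cones have no common point. So their strict
transforms lie in $|6(H-E)|$ and have no common point on $E$.
\end{proof}

\subsection{Descent}\label{subsec:descent}
We now remove the choices made over $\Kbar$.

\subsection*{Proof of Theorem~\ref{thm:structure}}
A non-central element of $\widetilde\Gamma$ has two eigenspaces of dimension
$4$, which are both symplectic or both Lagrangian. Its fixed locus in $L$ is
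accordingly $\LG(2,4)^2$ or a union of Grassmannians of a $4$-dimensional
space, and so has codimension at least $4$. By the Reid--Tai criterion
\cite[\S4]{Rei}, the quotients $L/\Gamma$ and $\widetilde L/\Gamma$ have
canonical singularities. Moreover, the open set $L^\circ\subset L$ where
$\Gamma$ acts freely is simply connected, and $L^\circ/\Gamma$ is the smooth
locus of $L/\Gamma$.

Let $\widetilde Z$ be a smooth projective model of $Z$ over $K$ on which the
map to $\WW$ is a morphism. On any variety mapping to $\WW$ we write $N$ for
the pull-back of $\cO_\WW(6)$. Define the $K$-scheme
\[
Y=\Proj\bigoplus_{n\ge0}\H^0\big(\widetilde Z,n(2K_{\widetilde Z}+3N)\big).
\]
Over $\Kbar$ this ring can be computed on any model with canonical
singularities that maps to $\WW$, and in particular on $\widetilde L/\Gamma$.
The map $\widetilde L\to\widetilde L/\Gamma$ is \'etale in codimension one, and
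by Theorem~\ref{thm:base}
\[
2K_{\widetilde L}+3N=2(-5H+9E)+18(H-E)=8H.
\]
Therefore $Y_{\Kbar}\cong L/\Gamma$, and the natural map
$\widetilde Z\dashrightarrow Y$ is birational over $K$.

Let $o\in Y(\Kbar)$ be the image of $P$. It is a smooth point, and it is the
only point where $Y\dashrightarrow\WW$ is undefined, so it is $K$-rational. Now
$(L^\circ,P)$ is the pointed universal cover of $(Y^{\mathrm{sm}}_{\Kbar},o)$.
It is unique up to a unique isomorphism, so it descends to $K$, together with
its group $\Gamma$ of covering transformations. Normalising $Y$ in this cover
gives a $K$-form of $L$, which we still call $L$, with $P\in L(K)$ and
$L/\Gamma=Y$. By \eqref{eqn:H} this proves the first assertion.

For the second, squaring in $\widetilde\Gamma$ defines a non-degenerate
quadratic form on $\Gamma(\Kbar)$. The Galois action preserves this form, since
$\widetilde\Gamma$ is the preimage of $\Gamma$ in the simply connected cover of
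$\Aut L$. The two orthogonal groups in dimension $6$ over $\FF_2$ have orders
$40320$ and $51840$, and the larger one is $W(E_6)$ acting on $E_6/2E_6$. So it
suffices to show that the Galois group of $K\Qbar$ acts through a group of
order at least $51840$. It permutes the $27$ lines of $S$ through $W(E_6)$
\cite{Har}, so it is enough to show that an element acting trivially on
$\Gamma(\Kbar)$ fixes every line.

For each line $\ell'\subset S$, the cubics on which $\ell'$ is not of the first
type form a hyperplane $h_{\ell'}=0$ of $\WW$, where $h_{\ell'}$ is a linear
function of the restriction $f_1|_{\ell'}$. Skew lines give distinct
hyperplanes, since the restrictions of a quadric to them are independent. As
$W(E_6)$ is primitive on the lines, all $27$ hyperplanes are distinct. Since
$\Psi$ is dominant, they pull back to $27$ distinct members of $|H|$, which the
Galois group permutes as it does the lines. The member attached to $\ell$ is
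$L\setminus\Symp(V)$. It is determined by $\iota$, being the complement of the
open orbit of the centraliser of $\iota$ in $\Aut L$. So an element that fixes
all Galois conjugates of $\iota$ fixes all the lines. \qed

\subsection*{Proof of Theorem~\ref{thm:CH0}}
The variety $L$ is a projective homogeneous space with a $K$-point, so it is
rational over $K$ by the Bruhat decomposition. The field $K$ is stably rational
over $\QQ$ \cite[Thm.~3.1]{LS}. Hence $\cH$ has a stably rational cover of
degree $64$. It also has one of degree $27$, namely the moduli space of
quadruples $(X,\delta,\ell,\Pi)$ with $\ell\subset X\cap\Pi$: this is
birational to $\cF\times\PP^2$, and Theorem~\ref{thm:F} applies.

By \eqref{eqn:H}, for $d=27$ and $d=64$ there is therefore a generically finite
morphism $\varphi\colon T\to\widetilde\cA_4\times\PP^4$ of degree $d$, with $T$
smooth, projective and stably rational over $\QQ$. Let $c$ be a zero-cycle of
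degree $0$ on $(\widetilde\cA_4\times\PP^4)_k$. Then $\varphi^*c$ has degree
$0$, so it vanishes in $\CH_0(T_k)$, and $dc=\varphi_*\varphi^*c=0$. As $27$
and $64$ are coprime, $c=0$. Finally $T$ has a rational point, so the degree
map is also surjective. The factor $\PP^4$ does not change $\CH_0$. \qed

\section{Weak approximation}\label{sec:WA}

Throughout this section $k$ is a number field. We combine descent along
$L\to L/\Gamma$ with the fibration method, choosing the fibre by Hilbert's
irreducibility theorem as in~\cite{Hri}.

\subsection{Twists}\label{subsec:twists}

\begin{lemma}\label{lem:forms}
A form of $\LG(4,8)$ over a $p$-adic field has a rational point. A form over
$k$ with points at all real places is rational over $k$.
\end{lemma}
\begin{proof}
Forms of $\LG(4,8)$ correspond to central simple algebras of degree $8$ with a
symplectic involution, and have a point exactly when the involution is
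hyperbolic. Over a local or global field such an involution is adjoint to a
hermitian form $\langle d_1,\dots,d_4\rangle$ over a quaternion algebra. By
Jacobson's theorem \cite[Ch.~10, \S1]{Sch}, this is hyperbolic if and only if
the quadratic form $\langle d_1,\dots,d_4\rangle\otimes n$ is, where $n$ is the
norm form. The latter lies in the cube of the fundamental ideal of the Witt
ring. So it is always hyperbolic over a $p$-adic field, and is hyperbolic over
$k$ if it is so at the real places. As before, a form with a point is rational.
\end{proof}

\begin{lemma}\label{lem:cohomology}
Let $M=E_6/2E_6$, with $\Gal(\overline k/k)$ acting through a surjection onto
$W(E_6)$. Let $\Sigma$ be a finite set of places, containing the archimedean
places, those above $2$, and those where $M$ is ramified. Given
$\zeta_v\in\H^1(k_v,M)$ for $v\in\Sigma$, there is a class $\zeta\in\H^1(k,M)$
that restricts to the $\zeta_v$ and is ramified at no more than one place
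outside $\Sigma$.
\end{lemma}
\begin{proof}
The module $M$ is absolutely irreducible, and is self-dual for its bilinear
form. We first check that $\H^1(W(E_6),M)=0$. Let $c$ be a cocycle and $s_i$
the reflection in a simple root $r_i$. The class of $c$ in
$\H^1(\langle s_i\rangle,M)=r_i^\perp/\langle r_i\rangle$ is fixed by the
centraliser of $s_i$, which acts through $\Symp_4(\FF_2)$. So the class is zero
and $c(s_i)=c_ir_i$ with $c_i\in\FF_2$. The $r_i$ form a basis of $M$, so there
is an $m$ with $(m,r_i)=c_i$ for all $i$, and $c$ is the coboundary of $m$.

Let $k'$ be the splitting field of $M$, and $\Lambda\subset\H^1(k,M)$ the finite
group of classes unramified outside $\Sigma$. By the above, $\Lambda$ injects
into $\Hom(\Gal(\overline k/k'),M)$. The image of the evaluation map
\[
\Gal(\overline k/k')\longrightarrow\Hom(\Lambda,M)=\Lambda^*\otimes M
\]
is a submodule, so it equals $\Lambda'\otimes M$ for a subspace
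$\Lambda'\subset\Lambda^*$. The injectivity just noted forces
$\Lambda'=\Lambda^*$.

Define $\psi\in\Lambda^*$ by
$\psi(\eta)=\sum_{v\in\Sigma}\inv_v(\zeta_v\cup\eta)$, where we identify
$\frac12\ZZ/\ZZ$ with $\FF_2$. Choose $m,m'\in M$ with $(m,m')=1$. By
Chebotarev's theorem there is a place $v_0\notin\Sigma$, split in $k'$, with
$\eta(\mathrm{Frob}_{v_0})=\psi(\eta)m'$ for all $\eta\in\Lambda$. Let $\varpi$
be a uniformiser at $v_0$, and put
\[
\zeta_{v_0}=\varpi\otimes m\in k_{v_0}^\times\otimes M=\H^1(k_{v_0},M).
\]
Then $\inv_{v_0}(\zeta_{v_0}\cup\eta)=\psi(\eta)$. So the family
$(\zeta_v)_{v\in\Sigma\cup\{v_0\}}$ is orthogonal to $\Lambda$. By Poitou--Tate
duality \cite[Thm.~2.3.4]{MR} there is a global class that equals $\zeta_v$ for
$v\in\Sigma$, differs from $\zeta_{v_0}$ by an unramified class, and is
unramified elsewhere.
\end{proof}

\subsection{Weak approximation for $\cA_4$}\label{subsec:WA}
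We spread out Theorem~\ref{thm:structure} over a smooth dense open subset $B$
of the moduli space of cubic surfaces. This gives a smooth projective family
$\cL\to B$ of forms of $\LG(4,8)$, acted on by a finite \'etale group scheme
$\Gamma$. Let $\cL^\circ$ be the open set where the action is free. We may
assume that its complement has codimension at least $4$ in each fibre, and that
$P$ extends to a section of $\cL^\circ\to B$. The quotient
$\cY=\cL^\circ/\Gamma$ is smooth over $B$, and is birational to
$\cA_4\times\PP^4$ over $\QQ$.

\subsection*{Proof of Theorem~\ref{thm:WA}}
It suffices to prove weak approximation for $\cY$. Let $\Sigma$ be a finite set
of places, and let $W_v\subset\cY(k_v)$ be non-empty and open for $v\in\Sigma$.
As $\cY$ has rational points, we may assume that $\Sigma$ contains the
archimedean places.

The images of the $W_v$ in $B(k_v)$ are open, and $B$ satisfies weak
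approximation because it is stably rational. By Theorem~\ref{thm:structure},
the Galois group of $k$ acts on $\Gamma_b$ through the whole of $W(E_6)$ for all
$b\in B(k)$ outside a thin set. A thin set can be avoided by imposing open
conditions at finitely many places outside $\Sigma$ \cite[Thm.~3.5.3]{Ser}. So
we can choose such a $b$ for which the fibre $\cY_b$ contains a point
$y_v\in W_v$ for each $v\in\Sigma$.

Let $\zeta_v\in\H^1(k_v,\Gamma_b)$ be the class of the fibre of
$\cL_b^\circ\to\cY_b$ at $y_v$. Apply Lemma~\ref{lem:cohomology} to a
sufficiently large set $\Sigma'\supset\Sigma$, taking $\zeta_v=0$ for
$v\in\Sigma'\setminus\Sigma$. We obtain a class $\zeta\in\H^1(k,\Gamma_b)$ such
that each $y_v$ lifts to a $k_v$-point of the twist $\cL_b^\zeta$. By
Lemma~\ref{lem:forms} this twist is rational over $k$, so it has a $k$-point
arbitrarily close to the lifts. The image of that point in $\cY$ lies in every
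$W_v$. \qed

\subsection{Fields of definition}\label{subsec:alpha}
To prove Theorem~\ref{thm:obstruction} we follow the class $\alpha$ through
this argument. We return to the variety $Y=L/\Gamma$ over $K$, and write
$\widetilde Y=\widetilde L/\Gamma$ for its blow-up at $o$.

An effective divisor $D\in|dH|$ on $L_{\Kbar}$ has multiplicity at most $4d$ at
each point, since in a chart of symmetric $4\times4$ matrices it is defined by a
polynomial of degree at most $4d$. So its strict transform $\widetilde D$
satisfies
\begin{equation}\label{eqn:degree}
N^9\cdot\widetilde D\ge6^9(768d-64\cdot4d)=512\cdot6^9d.
\end{equation}
In particular $\Psi$ contracts no divisor.

\begin{lemma}\label{lem:unramified}
The pull-back of $\alpha$ to $K(Y)$ lies in $\Br(Y^{\mathrm{sm}})$.
\end{lemma}
\begin{proof}
By purity we need only consider divisors. The bases of the $3$-torsion of a
ppav, taken up to sign, form a torsor over $U$ under $\GL_8(\FF_3)/\{\pm1\}$,
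and $\alpha$ is the obstruction to lifting it to $\GL_8(\FF_3)$. Suppose that
the inertia group of a divisor in this torsor has odd order. Then on the
decomposition group the obstruction is inflated from the quotient by inertia, so
$\alpha$ is unramified. Since $L\to Y$ is \'etale in codimension one, it is
therefore enough to embed $\Kbar$ in $\CC$ and show that the local monodromy of
our ppavs around each prime divisor $D\subset L_{\Kbar}$ is unipotent up to
sign.

By \eqref{eqn:degree} the image of $D$ is a divisor in $\WW$. It corresponds to
a hypersurface in the space of all cubic forms in five variables over $\QQ$. If
this hypersurface dominates the moduli space of cubic threefolds, then the
generic point of $D$ maps to the generic point of $\cA_4$ and the monodromy is
trivial. Otherwise the hypersurface is invariant under $\GL_5$. In that case, at
the generic point of $D$ the cubic $X$ is smooth or is a general cubic with one
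node, and the hyperplane, hence also $\ell$, is general on it. By
\S\ref{subsec:cubics} we have $h\ne0$ there, so that $u=gz$ is defined, and
$Q_u$ has at worst one node.

Let $C_u\subset\PP^4$ be the intersection of the quadrics in the net $M_u$. For
good $u$, the rulings of the singular quadrics are defined by the square root of
a principal $4\times4$ minor, so they give the point $\vartheta_u(-1)$ of
$JQ_u$. Hence, by Theorem~\ref{thm:Donagi}, for general $u$ our ppav is the Prym
variety of an \'etale double cover of $C_u$.

We claim that if $Q_u$ has at worst one node then so has $C_u$. Suppose that the
quadrics are not transverse at $v\in C_u$. Then $M_u(q)v=0$ for some $q\in Q_u$.
In a basis starting with $v$ we have
\[
M_u=\begin{pmatrix}0&n^\top\\ n&M'\end{pmatrix},
\]
where $n$ is a vector of linear forms vanishing at $q$. So $Q_u$ is singular at
$q$, and the quadratic part of its equation is
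$-n^\top\mathrm{adj}(M'(q))\,n$. As this has rank two, $M'(q)$ is invertible and
the values of $n$ span a plane that is non-degenerate for $M'(q)^{-1}$. The
first condition shows that $q$ determines $v$. The second shows that $M'(q)$ is
non-degenerate on the annihilator of that plane, which is the tangent space of
$C_u$ at $v$. So $v$ is a node, and the claim follows.

The monodromy of $C_u$ around $D$ is thus a power of a Dehn twist. Up to the
covering involution, it lifts to the double cover as a product of powers of Dehn
twists in disjoint circles. So on the Prym variety it is unipotent up to sign.
\end{proof}

\begin{lemma}\label{lem:constant}
The class $\alpha_0=\alpha(o)\in\Br K$ comes from $\Br\QQ$.
\end{lemma}
\begin{proof}
Near a general nodal cubic, the vanishing cycle defines a non-zero point of
$JX[2]$. It is even, because its Picard--Lefschetz transvection preserves the
quadratic form on $JX[2]$ that takes the value $1$ exactly at the even points.
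So there is a divisor $J_0$ on a model of $\RC$ that maps birationally to the
divisor of nodal cubics. Its preimage in $\cH$ is generically a $\PP^4$-bundle
over $J_0$. This defines a divisor $J\subset\widetilde Y$ mapping birationally
to the divisor of nodal cubics in $\WW$.

The latter divisor is the image of the morphism $\PP^9\to\WW$ that sends a
quadric $q$ to $f+\tau q$, and under which $\cO_\WW(6)$ pulls back to
$\cO_{\PP^9}(6)$. So $N^9\cdot J\le6^9$. By \eqref{eqn:degree}, every divisor on
$\widetilde Y$ other than the exceptional one has degree at least $8\cdot6^9$.
Hence $J$ is the exceptional divisor, and the value of $\alpha$ at its generic
point is $\alpha_0$.

On the other hand $\alpha$ is pulled back from $\RC$. As it is unramified along
$J$, it is unramified along $J_0$, and its value on $J$ is pulled back from
$J_0$. So this value depends only on the isomorphism class of the cubic
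$f+\tau q$, which is unchanged if we replace $f$ by $f+lq$ with $l$ linear.
Regard $\alpha_0$ as a class on an open subset of the space of cubic forms in
four variables. We have shown that $\alpha_0(f)=\alpha_0(f+lq)$ for generic
$f,l,q$, and hence that $\alpha_0(f)=\alpha_0(f')$ for
$f'=f+\sum_{i=1}^4l_iq_i$ with generic $l_i,q_i$. The forms $f$ and $f'$ are
independent and generic, and $\QQ(f,l_i,q_i)$ is purely transcendental over
$\QQ(f,f')$. So the equality holds in $\Br\QQ(f,f')$, and it remains to
specialise $f'$ to a rational point.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:obstruction}}
By Lemmas~\ref{lem:unramified} and~\ref{lem:constant} we may shrink $B$ so that
$\alpha\in\Br\cY$, with constant value $\alpha_0$ along the image of the section
$P$. Enlarge $\Sigma$ to contain the archimedean places and those where
$\alpha_0$ is non-zero. At the new places $\beta_v=0$, and we let
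$a_v\in U(k_v)$ be the moduli point of any ppav over $k_v$. The function
$\alpha$ is locally constant on $U(k_v)$. So there are non-empty open sets
$W_v\subset\cY(k_v)$ on which $\alpha=\beta_v$, and which map into given
neighbourhoods of the $a_v$. Choose $b$, $y_v$ and $\zeta_v$ as in the proof of
Theorem~\ref{thm:WA}.

Let $\zeta$ be a class in $\H^1$ of $\Gamma_b$, over $k$ or over a completion,
such that $\cL_b^\zeta$ has a point. By purity the pull-back of $\alpha$ extends
over the whole of this smooth projective rational variety. So it is a constant
class, which we call $\alpha(\zeta)$. We have $\alpha(0)=\alpha_0$, and
$\alpha(\zeta_v)=\beta_v$ for $v\in\Sigma$.

For all but finitely many $v$, the torsor $\cL_b^\circ\to\cY_b$ and the class
$\alpha$ extend over the ring of integers of $k_v$. If moreover the residue
field is large enough, then every unramified twist of $\cL_b^\circ$ has an
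integral point, by the Lang--Weil estimates and Hensel's lemma. At such places
$\alpha$ vanishes on all unramified classes. Take $\Sigma'$ large enough to
contain all the other places, and let $\zeta\in\H^1(k,\Gamma_b)$ be given by
Lemma~\ref{lem:cohomology}, again with $\zeta_v=0$ for
$v\in\Sigma'\setminus\Sigma$.

As before, $\cL_b^\zeta$ has a $k$-point whose image lies in every $W_v$, and so
gives a point $a\in U(k)$ close to the $a_v$. The class
$\alpha(a)-\beta=\alpha(\zeta)-\beta$ is trivial at the places of $\Sigma'$ and
at every place where $\zeta$ is unramified. This leaves at most one place, so the
class is zero by the Albert--Brauer--Hasse--Noether theorem. \qed

\subsection*{Proof of Corollary~\ref{cor:lifting}}
Let $A_v$ be ppavs over $k_v$, for $v$ in a finite set $\Sigma$. By
\cite[Lem.~4.1]{LS} we may assume that their moduli points lie in $U$. By
Theorem~\ref{thm:obstruction} with $\beta=0$, there is a ppav $A$ over $k$ whose
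moduli point is arbitrarily close to theirs. The map $\ucA_4\to\cA_4$ is smooth
over $U$, hence open on $k_v$-points. So for each $v$ some quadratic twist of
$A_{k_v}$ is close to $A_v$. Since
$k^\times\to\prod_{v\in\Sigma}k_v^\times/k_v^{\times2}$ is surjective, a single
twist of $A$ over $k$ is close to all the $A_v$. The statement about reductions
follows by \cite[Lem.~4.10]{LS}. \qed

\end{document}
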